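\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,fullpage,times}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Eigengaps and Connectivity: A Sharp Threshold at Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In spectral clustering, the number of clusters is usually taken to be an index $k$ after which the eigenvalues of the graph Laplacian jump. We ask how large the jump must be before it forces the graph to have $k$ clusters. In earlier results of this kind, the required jump or the resulting bound grows with $k$. We show that a ratio $\lambda_{k+1}/\lambda_k\ge 2+\eps$ is enough. It guarantees $k$ disjoint sets of conductance at most $C(\eps)\lambda_k/\sqrt{\lambda_{k+1}}$, for every graph and every $k$. The number 2 cannot be lowered. We also show that, when the ratio is large, the first $k$ eigenfunctions span nearly the same space as $k$ indicator functions, with an error bound that does not involve $k$. The proofs replace the Laplacian by the diffusion operator at a fixed scale.
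\end{abstract}

\tableofcontents

\section{Introduction}

Spectral clustering takes the number of clusters as an input, and the standard way to supply it is the eigengap heuristic (von Luxburg, 2007). One lists the eigenvalues $0=\lambda_1\le\lambda_2\le\cdots$ of the graph Laplacian and looks for a $k$ such that $\lambda_{k+1}$ is much larger than $\lambda_k$. The usual justification starts from $k$ clear clusters and deduces a gap. A user needs the converse, since the gap is what the user sees.

Two examples show what is at stake. Suppose first that a graph consists of $k$ well connected pieces joined by very light edges. Then $\lambda_{k+1}/\lambda_k$ is huge, and the first $k$ eigenfunctions are nearly constant on each piece. Now take the walk on $\{-1,1\}^d$ that resamples each coordinate with a small fixed probability. At $k=d+1$ the eigenvalues almost double. But for large $d$ there are no clusters, since the walk leaves any set of mass $1/k$ almost at once. So a gap can mislead, and we are led to the following problem:
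\begin{quote}
{\sf How large must $\lambda_{k+1}/\lambda_k$ be to guarantee $k$ disjoint sets of conductance $O(\sqrt{\lambda_k})$? Can both the ratio and the implied constant be independent of $k$?}
\end{quote}
Conductance $O(\sqrt{\lambda_k})$ is what Cheeger's inequality gives when $k=2$. For general $k$ and no gap, an extra factor $\sqrt{\log k}$ is sufficient and cannot be avoided (Li, 2026; Lee, Oveis Gharan and Trevisan, 2014).

The effect of a gap has been studied by Davies (1982), Kwok et al.\ (2013), Lee, Oveis Gharan and Trevisan (2014), Oveis Gharan and Trevisan (2014) and Sinop (2016), among others. These results leave the problem open, because each has at least one of three limitations: (i) the required gap or the resulting bound grows with $k$, (ii) fewer than $k$ sets are produced, or (iii) the hypothesis already assumes that $k$ good clusters exist.

This paper has three aims:
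\begin{enumerate}
\item to prove that a fixed ratio guarantees all $k$ sets, with a constant free of $k$,
\item to show that the critical ratio is exactly 2,
\item to show that a large ratio forces the eigenfunctions to be close to step functions, again uniformly in $k$.
\end{enumerate}

Our starting point is an idea of Lee and Wasserman (2008). They study connectivity through the diffusion operator $\bA_t$ at a fixed scale $t$, in place of its generator. Their reason is statistical: $\bA_t$ has the same eigenfunctions as the generator but is a better behaved object to estimate. We make the same substitution for a combinatorial purpose. At the scale $t\asymp 1/\lambda_k$, the first $k$ eigenvalues of $I-\bA_t$ are small constants while the operator is still bounded by one. This lets us cut the diffusion map along rough sets. The positivity of $\bA_t$ then shows that the cut costs almost nothing.

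\section{Review of Cheeger Inequalities and Eigengaps}

\subsection{Conductance and Eigenvalues}

Let $V$ be a finite set and let $A$ be a transition matrix on $V$ that is reversible with respect to a positive probability measure $\mu$. Thus $w(x,y)=\mu(x)A(x,y)$ is symmetric. We call this a {\em chain}; it is the same thing as the random walk on a weighted graph, with loops allowed. The Laplacian $L=I-A$ acts on $L^2(\mu)$ and has eigenvalues $0=\lambda_1\le\lambda_2\le\cdots\le 2$. The energy and the Rayleigh quotient of a function are
$$
\cE(f)=\langle f,Lf\rangle=\frac12\sum_{x,y}w(x,y)|f(x)-f(y)|^2,\qquad
\cR(f)=\frac{\cE(f)}{\|f\|^2}.
$$
We use the same notation for vector-valued functions, on which operators act coordinatewise.

Write $w(S,T)=\sum_{x\in S,\,y\in T}w(x,y)$ and $\partial S=w(S,S^c)$. The {\em conductance} of a nonempty set is $\phi(S)=\partial S/\mu(S)$. We call $S$ an {\em $\alpha$-expander} if
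$$
w(B,S\setminus B)\ge\alpha\min\{\mu(B),\mu(S\setminus B)\}\quad\mbox{for all }B\subset S .
$$
There are two standard measures of how well the chain splits into $k$ pieces:
$$
\phi_k=\min_{S_1,\ldots,S_k}\max_i\phi(S_i),\qquad
\Lambda_k=\inf_{u_1,\ldots,u_k}\max_i\cR(u_i).
$$
Here the $S_i$ are disjoint nonempty sets and the $u_i$ are nonzero functions with disjoint supports. The second quantity appears in Miclo (2008). One always has
\begin{equation}\label{eq:easy}
\lambda_k/2\le\Lambda_k\le\phi_k\le\sqrt{2\Lambda_k};
\end{equation}
see Section~\ref{sec:tools}. If $\lambda_k=0$, the chain has at least $k$ components and there is nothing to study. So we assume $\lambda_k>0$ throughout.

Lee, Oveis Gharan and Trevisan (2014) proved that $\phi_k=O(k^2\sqrt{\lambda_k})$ and $\phi_k=O(\sqrt{\lambda_{2k}\log k})$. Louis et al.\ (2012) independently obtained a bound of the second type. Li (2026) recently proved that
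\begin{equation}\label{eq:li}
\phi_k\le C\sqrt{\lambda_k\log(k+1)},
\end{equation}
which is best possible when nothing is known about $\lambda_{k+1}$.

\subsection{Results That Assume a Gap}

Davies (1982) showed that a large gap after $k$ eigenvalues of a symmetric Markov semigroup gives $k$ metastable regions, with errors that depend on $k$. The closest result to ours is Theorem 1.3 of Lee, Oveis Gharan and Trevisan (2014):
\begin{equation}\label{eq:lgt}
\lambda_{4k}\ge C(\log k)^2\lambda_{2k}\quad\Longrightarrow\quad\phi_k=O(\sqrt{\lambda_{2k}}).
\end{equation}
It removes the logarithm from the conclusion, but it needs a growing gap and gives up half of the sets. Kwok et al.\ (2013) proved that $\phi_k=O(lk^6)\,\lambda_k/\sqrt{\lambda_l}$ for $l>k$. Oveis Gharan and Trevisan (2014) obtained a partition into $k$ expanders when $\lambda_{k+1}\ge Ck^2\sqrt{\lambda_k}$. See Sun, Zhang and Zhou (2026) for recent work on such decompositions.

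Another line of work compares $\lambda_{k+1}$ with the conductance of the best $k$-way partition, not with $\lambda_k$ (Peng, Sun and Zanetti, 2017; Macgregor and Sun, 2022). In that setting Sinop (2016) needs only a constant ratio. These papers explain how to recover clusters that are assumed to exist. Our hypotheses involve eigenvalues alone.

\section{The Diffusion Operator}

\subsection{Continuous Time}

{\bf Definitions.} The diffusion operator at scale $t$ is $\bA_t=e^{-tL}$. It is itself a chain, reversible with respect to $\mu$, and $0\le\bA_t\le I$ as an operator. Its weights, energy and conductance are
$$
w_t(x,y)=\mu(x)\bA_t(x,y),\qquad
\cE_t(f)=\langle f,(I-\bA_t)f\rangle,\qquad
\phi^t(S)=\frac{\cE_t(1_S)}{\mu(S)}.
$$
We also need two counting functions. Let $N(\lambda)$ be the number of eigenvalues of $L$ that are at most $\lambda$. Let $n(\alpha)$ be the largest number of disjoint nonempty sets of conductance at most $\alpha$. Table~\ref{tab} collects the notation.

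\bigskip
\noindent{\bf Interpretation.} The number $\phi^t(S)$ is the probability that the walk, started from $\mu$ restricted to $S$, is outside $S$ at time $t$. The eigenvalues of $I-\bA_t$ are $1-e^{-t\lambda_j}$. If $t=\theta/\lambda_k$ with $\theta$ a small constant, then a ratio near 2 between $\lambda_{k+1}$ and $\lambda_k$ is almost preserved. Meanwhile $\cE_t(f)\le\|f\|^2$ for every $f$, so an error that is small in $L^2$ is also small in energy.

\begin{table}
\caption{Notation}\label{tab}
\begin{center}
\begin{tabular}{lllll}\hline
Chain & Weights & Energy & Conductance & Laplacian eigenvalues\\ \hline
$A$ & $w$ & $\cE$ & $\phi$ & $\lambda_j$\\
$\bA_t=e^{-tL}$ & $w_t$ & $\cE_t$ & $\phi^t$ & $1-e^{-t\lambda_j}$\\ \hline
\end{tabular}
\end{center}
\end{table}

\subsection{Squaring the Diffusion Map}

Let $f_1,\ldots,f_D$ be orthonormal functions in the span of the eigenfunctions with eigenvalue at most $\lambda$. We call $F=(f_1,\ldots,f_D)$ a {\em diffusion map}. Up to the scaling of its coordinates, it is a projection of the map of Coifman and Lafon (2006). It satisfies $\|F\|^2=D$ and $\cE(F)\le\lambda D$.

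For a vector $v$ put $\sigma(v)=v\otimes v/|v|$, with $\sigma(0)=0$. Let $c(v,v')$ be the cosine of the angle between $v$ and $v'$, taken to be zero if either vector vanishes. Then
\begin{equation}\label{eq:sigma}
|\sigma(v)|=|v|,\qquad
\sigma(v)\cdot\sigma(v')=|v||v'|\,c(v,v')^2,\qquad
|\sigma(v)-\sigma(v')|^2\le 2|v-v'|^2 .
\end{equation}
The inequality holds because the difference of its two sides is $(|v|-|v'|)^2+2|v||v'|(1-c)^2$.

So $\sigma(F)$ has the same norm as $F$ and at most twice the energy. This is where the number 2 comes from. In outline, there are two cases. If the coordinates of $\sigma(F)$ spread over many more than $D$ dimensions, they produce new eigenvalues below about $2\lambda$, which a gap forbids. If they do not, then $F$ points in similar directions at many pairs of points, and this produces many sets of small conductance. Most of the proof goes into making this argument deliver every one of the $k$ sets.

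\section{From Eigengaps to Clusters}

\subsection{The Threshold}

Our main result is the following. All proofs are in the Appendix.

\begin{theorem}\label{thm:main}
For each $\eps\in(0,1]$ there is a constant $C(\eps)$ such that, for every chain and every $k$,
$$
\lambda_{k+1}\ge(2+\eps)\lambda_k
\quad\Longrightarrow\quad
\Lambda_k\le C(\eps)\lambda_k\ \ \mbox{and}\ \ \phi_k\le\sqrt{2C(\eps)\lambda_k}.
$$
The bound on $\Lambda_k$ also holds for every symmetric Markov semigroup $(\bA_t)_{t>0}$ of compact operators on a probability space, with $\bA_t1=1$ and with $\cE$ its Dirichlet form.
\end{theorem}

Theorem~\ref{thm:main} is deduced from a counting inequality that assumes no gap at all.

\begin{theorem}\label{thm:count}
For each $\eps\in(0,1]$ and $M\ge1$ there is a constant $K=K(\eps,M)$ such that, for every chain and every $\lambda>0$,
$$
n(K\sqrt\lambda)\ \ge\ N(\lambda)-\frac{N((2+\eps)\lambda)-N(\lambda)}{M}.
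$$
\end{theorem}

Several comments are in order.
\begin{enumerate}
\item The constants do not depend on $k$, on the number of vertices, or on the sizes of the sets.
\item The ratio 2 is optimal. For any smaller ratio, $\phi_k/\sqrt{\lambda_k}$ is unbounded (Section~\ref{sec:cube}). So the logarithm in (\ref{eq:li}) can be removed above ratio 2, and cannot be removed below it.
\item Theorem~\ref{thm:count} says that each missing set is paid for by $M$ eigenvalues in the window $(\lambda,(2+\eps)\lambda]$. Taking $M=2$ and $\lambda=\lambda_{2k}$ gives
$$
\lambda_{4k}>(2+\eps)\lambda_{2k}\quad\Longrightarrow\quad\phi_k\le K(\eps,2)\sqrt{\lambda_{2k}}.
$$
This replaces $C(\log k)^2$ in (\ref{eq:lgt}) by $2+\eps$.
\item The gap need not be empty. If $\lambda_{k+r}>(2+\eps)\lambda_k$, take $M=r$ and $\lambda=\lambda_k$. The right side in Theorem~\ref{thm:count} then exceeds $k-1$, so $\phi_k\le K(\eps,r)\sqrt{\lambda_k}$.
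\item The semigroup statement covers weighted Laplacians on closed manifolds of any dimension, with no curvature assumption.
\end{enumerate}

\subsection{Large Gaps and Step Functions}

When the ratio is large, the sets also describe the eigenfunctions. Let $\Pi_k$ be the orthogonal projector onto the span of the first $k$ eigenfunctions. Given disjoint sets $S_1,\ldots,S_k$, let $\Pi_S$ be the orthogonal projector onto the span of their indicators.

\begin{theorem}\label{thm:large}
There is a universal constant $C_0$ with the following property. If a chain has $\lambda_{k+1}\ge C_0\lambda_k$, then there are disjoint nonempty sets $S_1,\ldots,S_k$ such that
\begin{equation}\label{eq:large}
\max_i\phi(S_i)\le\frac{C_0\lambda_k}{\sqrt{\lambda_{k+1}}},\qquad
\|\Pi_k-\Pi_S\|^2\le\frac{C_0\lambda_k}{\lambda_{k+1}},\qquad
\mu\Bigl(V\setminus\bigcup_iS_i\Bigr)\le\frac{C_0\lambda_k}{\lambda_{k+1}},
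\end{equation}
where the norm is the operator norm on $L^2(\mu)$. If in addition $\lambda_{k+1}^{3/2}\ge4C_0\lambda_k$, then each $S_i$ contains a $(\lambda_{k+1}/8)$-expander whose conductance obeys the same bound.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:large} together give
\begin{equation}\label{eq:combined}
\phi_k\le C'(\eps)\frac{\lambda_k}{\sqrt{\lambda_{k+1}}}
\quad\mbox{whenever}\quad\lambda_{k+1}\ge(2+\eps)\lambda_k .
\end{equation}
Indeed, use Theorem~\ref{thm:large} if the ratio is at least $C_0$, and use Theorem~\ref{thm:main} otherwise. The bound of Kwok et al.\ (2013) with $l=k+1$ has a factor $k^7$ in place of $C'(\eps)$.

\section{Examples}

\subsection{The Noisy Cube}\label{sec:cube}

This example is used by Lee, Oveis Gharan and Trevisan (2014) to show that (\ref{eq:li}) cannot be improved. It also shows that our threshold is sharp. Let $V=\{-1,1\}^d$ with the uniform measure, and fix $r\in(0,1)$. In one step, each coordinate is independently kept with probability $r$ and resampled otherwise. The eigenvalues of $L$ are $1-r^j$, with multiplicity $\binom dj$. For $k=d+1$,
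$$
\lambda_k=1-r,\qquad \lambda_{k+1}/\lambda_k=1+r .
$$
The inequality of Bonami (1970) states that $\langle f,Af\rangle\le\|f\|_{1+r}^2$. Hence $\phi(S)\ge1-\mu(S)^{(1-r)/(1+r)}$. One of any $k$ disjoint sets has mass at most $1/k$, so $\phi_k\to1$ as $d\to\infty$. Thus $\phi_k/\sqrt{\lambda_k}\to(1-r)^{-1/2}$. As $r\to1$, this limit tends to infinity while the ratio tends to 2.

\subsection{Spheres}

Consider the heat semigroup on the unit sphere $S^d$, $d\ge2$, with the uniform probability measure. For $k=d+2$ we have $\lambda_k=d$ and $\lambda_{k+1}=2(d+1)$, so the ratio is $2+2/d$. The logarithmic Sobolev inequality on the sphere is ${\rm Ent}(u^2)\le(2/d)\cE(u)$ (Mueller and Weissler, 1982). If the support of $u$ has mass at most $1/k$, then ${\rm Ent}(u^2)\ge\|u\|^2\log k$ by Jensen's inequality. Therefore $\Lambda_k\ge\frac12\lambda_k\log k$. So the bound on $\Lambda_k$ fails at $\eps=0$, and $C(\eps)$ must grow at least like $\log(1/\eps)$.

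\subsection{A Hub}

The sets in our theorems need not cover $V$, and this cannot be avoided. Take $k\ge2$ leaves and one hub. From a leaf, the walk moves to the hub with probability $q$ and otherwise stays put. From the hub, it moves to a uniformly chosen leaf. The eigenvalues are $0$, then $q$ with multiplicity $k-1$, then $1+q$. For small $q$ the ratio is as large as we like, and the leaves are the clusters. But in a partition into $k$ parts, the part containing the hub has at most one leaf. Its conductance is at least $(k-1)q/(kq+1)$, which tends to 1 as $k\to\infty$.

\section{Discussion}

An eigengap certifies clusters as soon as its ratio exceeds 2 by a fixed margin, however many clusters there are. We end with one consequence and two questions that we have not answered.

\subsection{Almost Idempotent Chains}

Suppose that a chain satisfies $\|A^2-A\|\le\eta$ on $L^2(\mu)$, with $\eta$ small. Then every eigenvalue of $A$ is within $2\eta$ of 0 or 1. By Theorem~\ref{thm:large}, $\|A-\Pi_S\|\le C\sqrt\eta$ for some family of disjoint sets, where $C$ is universal. (If all eigenvalues are near 1, take the singletons.) So the chain is close to the operation of averaging within clusters. Kitaev (2024) proves a dimension-free structure theorem for almost idempotent channels. He uses the completely bounded norm, which for a chain is the operator norm on $L^\infty$.

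\subsection{Constants and Algorithms}

Our constants are far too large for numerical use. The proof gives a $C(\eps)$ that is doubly exponential in a power of $1/\eps$, while the spheres only force $\log(1/\eps)$. We do not know the true order. The proof also chooses extremal families of sets, and we do not claim that it yields an efficient algorithm.

\section{Appendix}

\subsection{Level Sets, Tight Sets and Smoothing}\label{sec:tools}

We first recall three standard facts. For $u\ge0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:coarea}
\int_0^\infty\mu(u^2>s)\,ds=\|u\|^2,\qquad
\int_0^\infty\partial\{u^2>s\}\,ds=\frac12\sum_{x,y}w(x,y)|u(x)^2-u(y)^2|\le\sqrt{2\cE(u)}\,\|u\| .
\end{equation}
So the support of a nonzero $u$ contains a set of conductance at most $\sqrt{2\cR(u)}$. Next, if $u_1,\ldots,u_j$ have disjoint supports, then at most two of them are nonzero on any pair of points. Hence
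\begin{equation}\label{eq:disjoint}
\cE\Bigl(\sum_iu_i\Bigr)\le2\sum_i\cE(u_i),\qquad\mbox{and so}\qquad\lambda_j\le2\max_i\cR(u_i).
\end{equation}
These two facts, with $\cR(|u|)\le\cR(u)$ and $\cR(1_S)=\phi(S)$, give (\ref{eq:easy}). Finally, if $S$ is an $\alpha$-expander and $\bar f_S$ is the $\mu$-mean of $f$ on $S$, then
\begin{equation}\label{eq:poincare}
\sum_{x\in S}\mu(x)|f(x)-\bar f_S|^2\le\frac{2}{\alpha^2}\cdot\frac12\sum_{x,y\in S}w(x,y)|f(x)-f(y)|^2 .
\end{equation}
This is Cheeger's inequality (Sinclair and Jerrum, 1989) for the chain on $S$ in which jumps out of $S$ are suppressed.

Call a nonempty set $S$ {\em tight} if no nonempty subset of $S$ has smaller conductance. Every nonempty set contains a tight set of no larger conductance. The first part of the next lemma is a form of the splitting argument of Tanaka (2011) and of Oveis Gharan and Trevisan (2014).

\begin{lemma}\label{lem:tight}
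(a) If $S$ is tight and is not an $\alpha$-expander, then it splits into two nonempty sets of conductance less than $\phi(S)+2\alpha$.

\noindent(b) If $S_1,\ldots,S_p$ are disjoint tight sets and $T$ is any set, then
$$
\partial\Bigl(T\setminus\bigcup_iS_i\Bigr)\le\partial T+\sum_i\phi(S_i)\,\mu(T\cap S_i).
$$
\end{lemma}

\noindent{\bf Proof.} Let $S$ be tight and $B\subset S$. We have
$$
\phi(S)\bigl(\mu(S)-\mu(B)\bigr)\le\partial(S\setminus B)=\partial S-w(B,S^c)+w(B,S\setminus B),
$$
and therefore
\begin{equation}\label{eq:tight}
w(B,S^c)\le w(B,S\setminus B)+\phi(S)\mu(B).
\end{equation}
Thus $\partial B\le2w(B,S\setminus B)+\phi(S)\mu(B)$. Applying this to both sides of a cut that violates expansion proves (a). For (b), take $B=T\cap S$. Since $S\setminus B\subset T^c$ and $T\setminus S\subset S^c$,
$$
\partial(T\setminus S)=\partial T-w(B,T^c)+w(B,T\setminus S)\le\partial T-w(B,S\setminus B)+w(B,S^c).
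$$
By (\ref{eq:tight}) this is at most $\partial T+\phi(S)\mu(B)$. Now remove the sets $S_i$ one at a time. $\Box$

\bigskip
The next lemma returns from the diffusion operator to the generator. Smoothing an indicator and then thresholding it is a familiar device; Kun (2016) uses it to decompose graphs into expanders.

\begin{lemma}\label{lem:smooth}
Let $S_1,\ldots,S_m$ be disjoint sets with $\phi^t(S_i)\le1/16$. Then the functions $u_i=(\bA_t1_{S_i}-\frac12)_+$ are nonzero, have disjoint supports, and satisfy $\cR(u_i)\le16\,\phi^t(S_i)/t$. This also holds for the semigroups in Theorem~\ref{thm:main}.
\end{lemma}

\noindent{\bf Proof.} The functions $\bA_t1_{S_i}$ are nonnegative and their sum is at most 1, so at most one exceeds $\frac12$ at any point. Fix $S=S_i$. Since $0\le I-\bA_t\le I$, we have $\|1_S-\bA_t1_S\|^2\le\cE_t(1_S)\le\mu(S)/16$. Hence
$$
\|u_i\|\ge\|(1_S-\tfrac12)_+\|-\|1_S-\bA_t1_S\|\ge\tfrac14\sqrt{\mu(S)} .
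$$
Truncation does not increase energy, and $ze^{-2z}\le1-e^{-z}$ for $z\ge0$. So the spectral theorem gives $\cE(u_i)\le\cE(\bA_t1_S)\le\cE_t(1_S)/t$. $\Box$

\subsection{Proofs}

\noindent{\bf Proof of Theorem \ref{thm:main}.}
We use Theorem~\ref{thm:count}, which is proved next. Put
$$
K=K(\eps/2,1),\qquad\theta=\min\{\eps/10,(16K)^{-2}\},\qquad t=\theta/\lambda_k .
$$
The $k$th eigenvalue of $I-\bA_t$ is $1-e^{-\theta}<\theta$. Since $1-e^{-z}\ge z-z^2/2$, the next one is at least
$$
1-e^{-(2+\eps)\theta}\ge(2+\eps)\theta-\tfrac92\theta^2>(2+\eps/2)\theta .
$$
Apply Theorem~\ref{thm:count} to the chain $\bA_t$ with $\lambda=\theta$. We obtain $k$ disjoint sets with $\phi^t(S_i)\le K\sqrt\theta\le1/16$. Lemma~\ref{lem:smooth} gives $\Lambda_k\le1/t=\lambda_k/\theta$. So we may take $C(\eps)=1/\theta$, and the bound on $\phi_k$ follows from (\ref{eq:easy}).

Now let $\bA_t$ be a compact Markov operator on a general probability space. Let $E$ be conditional expectation with respect to a finite partition into sets of positive measure. By compactness, the partition can be chosen to make $\|\bA_t-E\bA_tE\|$ as small as we like. The operator $E\bA_tE$ defines a chain on the cells of the partition. Both eigenvalue inequalities above are strict, so they hold for this chain too. For a union of cells, its conductance in this chain equals $\phi^t$. The rest of the argument is unchanged. $\Box$

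\bigskip
\noindent{\bf Proof of Theorem \ref{thm:count}.}
We first fix the constants. Let $\theta=\eps/40$ and $\chi(z)=(1-\theta-z)_+$. By the Weierstrass theorem, there is a polynomial $\sum_ja_jz^j$ within $\theta^4/4$ of $\chi$ on $[0,1]$. Choose $\eta\in(0,1)$ so small that
\begin{equation}\label{eq:eta}
2\eta^{1/8}\sum_j|a_j|\le\frac{\theta^4}{4},\qquad\eta\le\frac{\theta^6}{9(M+1)} .
\end{equation}
Put $J=\lceil512/\eta^2\rceil$ and $K=8(80/\eta)^J$. These numbers depend only on $\eps$ and $M$.

Let $t=\theta/\lambda$ and $k=N(\lambda)$. Let $\mathcal H$ be the span of the first $k$ eigenfunctions. On $\mathcal H$ we have $I-\bA_t\le\theta$. If $n(K\sqrt\lambda)\ge k$ there is nothing to prove, so assume that $n(K\sqrt\lambda)<k$.

\medskip
{\em Step 1: Choosing the sets.}
Call a nonempty set {\em good} if $\phi^t(S)\le\theta+\theta^2$, and {\em bad} otherwise. Let $m$ be the largest number of disjoint good sets, and let $\Delta=k-m$. Since $\theta+\theta^2\le2\theta\le1/16$, Lemma~\ref{lem:smooth} gives $m$ disjointly supported nonnegative functions with $\cR\le32\lambda$. By (\ref{eq:coarea}), $n(8\sqrt\lambda)\ge m$. In particular,
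\begin{equation}\label{eq:deficit}
\Delta\ge k-n(K\sqrt\lambda)\ge1 .
\end{equation}

Consider the levels $8(80/\eta)^j\sqrt\lambda$ for $j=0,\ldots,J$. Along them, the function $n$ starts at $m$ or more and stays below $k$. So there are consecutive levels $\alpha$ and $\beta=80\alpha/\eta$ with
\begin{equation}\label{eq:plateau}
n(\beta)-n(\alpha)<\Delta/J\le\eta^2\Delta/512 .
\end{equation}
Take $n(\alpha)$ disjoint tight sets of conductance at most $\alpha$. By Lemma~\ref{lem:tight}(a), any of them that is not a $(\beta/4)$-expander splits into two sets of conductance at most $\beta$. By (\ref{eq:plateau}), fewer than $\eta^2\Delta/512$ are of this kind. Discard those, and call the remaining sets $S_1,\ldots,S_p$. Note that $p<k$. Put
$$
U=S_1\cup\cdots\cup S_p,\qquad W=V\setminus U .
$$
Disjoint subsets of $W$ with conductance at most $\beta$ can be added to $S_1,\ldots,S_p$. So any such family has at most
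\begin{equation}\label{eq:poor}
n(\beta)-p<\eta^2\Delta/256
\end{equation}
members.

\medskip
{\em Step 2: A diffusion map with mass on $W$.}
Let $g$ be the number of good sets among $S_1,\ldots,S_p$, and put $D=k-g$. Then $D\ge\Delta$, and the number $p-g$ of bad sets is less than $D$. Choose $D$ orthonormal functions in $\mathcal H$ that are orthogonal to the indicators of the $g$ good sets. Let $F:V\to\mathbb R^D$ be the resulting diffusion map, and write $F_U=1_UF$ and $F_W=1_WF$.

Let $\bar F$ equal the mean of $F$ on each $S_i$ and vanish on $W$. It also vanishes on the good sets. Each $S_i$ is a $(\beta/4)$-expander and $\beta\ge640\sqrt\lambda/\eta$. Summing (\ref{eq:poincare}) over $i$ gives
\begin{equation}\label{eq:flat}
\|F_U-\bar F\|^2\le\frac{32}{\beta^2}\,\lambda D\le\eta^2D .
\end{equation}
Let $e_i=1_{S_i}/\sqrt{\mu(S_i)}$, and let $\Pi_{\mathcal H}$ be the orthogonal projector onto $\mathcal H$. If $S_i$ is bad, then
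$$
\theta+\theta^2<\cE_t(e_i)\le\theta+1-\|\Pi_{\mathcal H}e_i\|^2 ,
$$
so $\|\Pi_{\mathcal H}e_i\|^2<1-\theta^2$. By Bessel's inequality,
$$
\|\bar F\|^2\le\sum_{S_i\ {\rm bad}}\|\Pi_{\mathcal H}e_i\|^2\le(1-\theta^2)D .
$$
The functions $\bar F$, $F_U-\bar F$ and $F_W$ are orthogonal and their sum is $F$. Therefore
\begin{equation}\label{eq:mass}
\|F_W\|^2\ge(\theta^2-\eta^2)D\ge\theta^2D/2 .
\end{equation}

\medskip
{\em Step 3: Its square is spread over many dimensions.}
Let $G=\sigma(F_W)$. By (\ref{eq:poor}), the inequality $D\ge\Delta$, and Lemma~\ref{lem:spread} below,
$$
\sum_{x,y\in W}\mu(x)\mu(y)\bigl(G(x)\cdot G(y)\bigr)^2\le\eta D .
$$
The left side is the squared Hilbert--Schmidt norm of the operator $\mathcal T$ on $L^2(\mu)$ with kernel $G(x)\cdot G(y)$. Hence every orthogonal projector $\Pi$ of rank $r$ on $L^2(\mu)$ satisfies
\begin{equation}\label{eq:rank}
\|\Pi G\|^2={\rm tr}(\Pi\mathcal T)\le\sqrt{r\eta D}.
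\end{equation}

\medskip
{\em Step 4: Cutting the map costs little energy.}
Let $s\ge0$. The function $\sigma(\bar F)$ is constant on each bad set and zero elsewhere. So all coordinates of $\bA_s\sigma(\bar F)$ lie in one subspace of dimension at most $D$. Also $\|\bA_s\sigma(\bar F)\|\le\sqrt D$. By (\ref{eq:rank}),
$$
\langle G,\bA_s\sigma(\bar F)\rangle\le\eta^{1/4}D .
$$
Now we use the positivity of the diffusion operator. Put
$$
b(x,y)=w_s(x,y)|F_W(x)||\bar F(y)|\ge0,\qquad c(x,y)=c(F_W(x),\bar F(y)).
$$
Then $\sum b=\langle|F_W|,\bA_s|\bar F|\rangle\le D$. By (\ref{eq:sigma}), $\sum bc^2=\langle G,\bA_s\sigma(\bar F)\rangle$. The Cauchy--Schwarz inequality gives
$$
|\langle F_W,\bA_s\bar F\rangle|=\Bigl|\sum bc\Bigr|\le\eta^{1/8}D .
$$
Together with (\ref{eq:flat}), this shows that $|\langle F_W,\bA_sF_U\rangle|\le2\eta^{1/8}D$ for every $s\ge0$. Take $s=0,t,2t,\ldots$ and use the polynomial approximation of $\chi$. By (\ref{eq:eta}),
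$$
|\langle F_W,\chi(\bA_t)F_U\rangle|\le\Bigl(\frac{\theta^4}{4}+2\eta^{1/8}\sum_j|a_j|\Bigr)D\le\frac{\theta^4D}{2}.
$$
The operator $\chi(\bA_t)$ vanishes on $\mathcal H$, so $\chi(\bA_t)F_W=-\chi(\bA_t)F_U$. Also $I-\bA_t\le\theta I+\chi(\bA_t)$. Using (\ref{eq:mass}), we conclude that
\begin{equation}\label{eq:cut}
\cE_t(F_W)\le\theta\|F_W\|^2+\frac{\theta^4D}{2}\le(\theta+\theta^2)\|F_W\|^2 .
\end{equation}

\medskip
{\em Step 5: Counting eigenvalues.}
For $f$ supported in $W$, define
$$
\cE'(f)=\frac12\sum_{x,y\in W}w_t(x,y)|f(x)-f(y)|^2+2\sum_{x\in W}w_t(x,U)|f(x)|^2 .
$$
This is $\cE_t(f)$ with the boundary term doubled. By (\ref{eq:sigma}) and (\ref{eq:cut}),
$$
\cE'(G)\le2\cE_t(F_W)\le(2\theta+2\theta^2)\|G\|^2 .
$$
Let $\gamma=2\theta+4\theta^2$, and note that $\gamma\le3\theta$. Let $\mathcal H'$ be the span of the eigenfunctions of the form $\cE'$ on $L^2(W,\mu)$ with eigenvalue at most $\gamma$. Then $\cE'(G)\ge\gamma(\|G\|^2-\|\Pi_{\mathcal H'}G\|^2)$. Hence, by (\ref{eq:mass}),
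$$
\|\Pi_{\mathcal H'}G\|^2\ge\frac{2\theta^2}{\gamma}\|G\|^2\ge\frac{\theta^3D}{3}.
$$
Comparing with (\ref{eq:rank}) and using (\ref{eq:eta}), we get
$$
\dim\mathcal H'\ge\frac{\theta^6D}{9\eta}\ge(M+1)D .
$$

Let $f\in\mathcal H'$, and let $\zeta=\sum_i\zeta_i1_{S_i}$, where the sum is over the good sets. We estimate $\cE_t(f+\zeta)$ pair by pair. Pairs inside one $S_i$ contribute nothing. For pairs in different blocks of the partition $W,S_1,\ldots,S_p$, we use $(a-a')^2\le2a^2+2a'^2$. This gives
$$
\cE_t(f+\zeta)\le\cE'(f)+2\sum_i\zeta_i^2\,w_t(S_i,S_i^c)
\le\gamma\|f\|^2+(2\theta+2\theta^2)\|\zeta\|^2\le\gamma\|f+\zeta\|^2 .
$$
By the min-max principle, $I-\bA_t$ has at least $g+(M+1)D=k+MD$ eigenvalues that are at most $\gamma$. Since $\eps=40\theta$,
$$
1-e^{-(2+\eps)\theta}\ge2\theta+40\theta^2-\tfrac92\theta^2>\gamma .
$$
So the corresponding eigenvalues of $L$ are at most $(2+\eps)\lambda$. By (\ref{eq:deficit}),
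$$
N((2+\eps)\lambda)-N(\lambda)\ge MD\ge M\Delta\ge M\bigl(N(\lambda)-n(K\sqrt\lambda)\bigr).\quad\Box
$$

\bigskip
It remains to prove the lemma used in Step 3. The idea of localizing a spectral embedding to cones, whose mass is limited by isotropy, is due to Lee, Oveis Gharan and Trevisan (2014).

\begin{lemma}\label{lem:spread}
Let $F:V\to\mathbb R^D$ have orthonormal coordinates and $\cE(F)\le\lambda D$. Let $U$ be a union of disjoint tight sets of conductance at most $\alpha$, where $\alpha\ge\sqrt\lambda$, and let $W=V\setminus U$. Let $\eta\in(0,1)$ and suppose that
\begin{equation}\label{eq:HS}
\sum_{x,y\in W}\mu(x)\mu(y)\bigl(\sigma(F(x))\cdot\sigma(F(y))\bigr)^2>\eta D .
\end{equation}
Then $W$ contains more than $\eta^2D/256$ disjoint nonempty sets of conductance at most $80\alpha/\eta$.
\end{lemma}

\noindent{\bf Proof.} Orthonormality means that
\begin{equation}\label{eq:iso}
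\sum_y\mu(y)\bigl(v\cdot F(y)\bigr)^2=|v|^2\quad\mbox{for all }v\in\mathbb R^D .
\end{equation}
Put $\rho(B)=\sum_{x\in B}\mu(x)|F(x)|^2$, so that $\rho(V)=D$. Let $a=\sqrt{\eta/8}$ and $\beta=80\alpha/\eta=10\alpha/a^2$. Define
$$
u_y(x)=\bigl(|F(x)\cdot F(y)|-a|F(x)||F(y)|\bigr)_+ ,
$$
which is symmetric in $x$ and $y$. These functions have four properties:
\begin{enumerate}
\item[(i)] $\sum_y\mu(y)u_y(x)^2\le|F(x)|^2$ for every $x$;
\item[(ii)] $\rho({\rm supp}\,u_y)\le a^{-2}$ for every $y$;
\item[(iii)] $\sum_y\mu(y)\cE(u_y)\le6\lambda D$;
\item[(iv)] $\sum_y\mu(y)\|1_Wu_y\|^2\ge a^2D$.
\end{enumerate}
Property (i) is immediate from (\ref{eq:iso}). For (ii) we may assume $F(y)\ne0$. On the support of $u_y$ we have $a^2|F(x)|^2|F(y)|^2\le(F(x)\cdot F(y))^2$. Sum over $x$ and use (\ref{eq:iso}).

For (iii), fix $x,x'$ and put $v=F(x)-F(x')$. Then $|u_y(x)-u_y(x')|\le|v\cdot F(y)|+a|v||F(y)|$. The left side vanishes unless $y$ lies in the support of $u_x$ or of $u_{x'}$. By (ii) and (\ref{eq:iso}),
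$$
\sum_y\mu(y)|u_y(x)-u_y(x')|^2\le2|v|^2+2a^2|v|^2\cdot2a^{-2}=6|v|^2 .
$$
Summing against $\frac12w(x,x')$ gives (iii).

For (iv), note that the squared inner product in (\ref{eq:HS}) equals $(F(x)\cdot F(y))^2c^2$, where $c=c(F(x),F(y))$. By (\ref{eq:iso}), the pairs with $|c|\le2a$ contribute at most $4a^2D=\eta D/2$. For the other pairs, $(F(x)\cdot F(y))^2\le4u_y(x)^2$. So the sum in (iv) is at least $\eta D/8=a^2D$.

Now take a maximal family of disjoint tight subsets of $W$, each with conductance at most $\beta$ and $\rho$-mass at most $a^{-2}$. Suppose that it has at most $\eta^2D/256=a^4D/4$ members. Then its union $R$ has $\rho(R)\le a^2D/4$. Let
$$
T_{y,s}=\{u_y^2>s\}\setminus(U\cup R).
$$
By (\ref{eq:coarea}), (i) and (iv),
$$
\sum_y\mu(y)\int_0^\infty\mu(T_{y,s})\,ds\ge a^2D-\rho(R)\ge\tfrac34a^2D .
$$
By Lemma~\ref{lem:tight}(b), (\ref{eq:coarea}), (i), (iii) and the Cauchy--Schwarz inequality,
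$$
\sum_y\mu(y)\int_0^\infty\partial T_{y,s}\,ds\le\sqrt{12\lambda}\,D+\alpha\rho(U)+\beta\rho(R)\le5\alpha D+\tfrac52\alpha D=\beta\cdot\tfrac34a^2D .
$$
So some nonempty $T_{y,s}$ has conductance at most $\beta$. Its $\rho$-mass is at most $a^{-2}$ by (ii). It contains a tight set of no larger conductance, which can be added to the family. This contradicts maximality. $\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{thm:large}.}
Let $C_1=C(1)\ge1$ be the constant from Theorem~\ref{thm:main}. Put $C_0=162C_1$ and $\delta=C_1\lambda_k/\lambda_{k+1}$, so that $\delta\le1/162$. The proof of Theorem~\ref{thm:main} gives nonnegative functions $u_1,\ldots,u_k$ with disjoint supports. We normalize them so that $\|u_i\|=1$, and then $\cE(u_i)\le\delta\lambda_{k+1}$. We round each of them by the step function method of Kwok et al.\ (2013).

Fix $i$ and write $u=u_i$. For $s\ge0$ let
$$
u^+=(u-s)_+,\qquad u^-=\bigl(\min\{u,s-u\}\bigr)_+ .
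$$
These functions have disjoint supports inside the support of $u$, and each has energy at most $\cE(u)$. By continuity we can choose $s>0$ with $\|u^+\|=\|u^-\|$. If this common norm is not zero, apply (\ref{eq:disjoint}) to $u^+$, $u^-$ and the other $k-1$ functions $u_j$. Since $\cR(u_j)<\lambda_{k+1}/2$, one of $u^\pm$ has Rayleigh quotient at least $\lambda_{k+1}/2$. In either case $\|u^\pm\|^2\le2\delta$. The function $h=u^++u^-$ is the distance from $u$ to the set $\{0,s\}$, and $\|h\|^2\le4\delta$.

For $\tau\in[s/3,2s/3]$ and $S=\{u>\tau\}$ we have $|u-s1_S|\le2h$. Hence
\begin{equation}\label{eq:step}
\|u-s1_S\|\le4\sqrt\delta\le\tfrac25,\qquad s^2\mu(S)\ge\tfrac9{25}>\tfrac13 .
\end{equation}
Let $v$ be $u$ clipped to $[s/3,2s/3]$, and let $Z=\{s/6<u<5s/6\}$. Then $\mu(Z)\le36\|h\|^2/s^2\le144\delta/s^2$. If $v(x)\ne v(y)$, then either $|u(x)-u(y)|\ge s/6$ or both points lie in $Z$. Therefore
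$$
\int_{s/3}^{2s/3}\partial\{u>\tau\}\,d\tau=\frac12\sum_{x,y}w(x,y)|v(x)-v(y)|
\le\frac{6\cE(u)}{s}+\sqrt{\frac{\cE(u)\mu(Z)}{2}}\le\frac{18\delta\sqrt{\lambda_{k+1}}}{s},
$$
where the last step uses $\lambda_{k+1}\le2$. So some $\tau$ gives $\partial S\le54\delta\sqrt{\lambda_{k+1}}/s^2$. By (\ref{eq:step}), $\phi(S)\le162\delta\sqrt{\lambda_{k+1}}$. Call this set $S_i$ and this height $s_i$. This proves the first bound in (\ref{eq:large}).

For $a\in\mathbb R^k$, let $f=\sum_ia_is_i1_{S_i}$ and $f'=\sum_ia_iu_i$. The supports are disjoint, so (\ref{eq:step}) gives $\|f-f'\|\le4\sqrt\delta|a|$ and $\|f\|\ge\frac35|a|$. By (\ref{eq:disjoint}),
$$
\|(I-\Pi_k)f'\|^2\le\cE(f')/\lambda_{k+1}\le2\delta|a|^2 .
$$
Hence $\|(I-\Pi_k)f\|\le10\sqrt\delta\,\|f\|$. Two orthogonal projectors of the same finite rank satisfy $\|\Pi_k-\Pi_S\|=\|(I-\Pi_k)\Pi_S\|$. So $\|\Pi_k-\Pi_S\|^2\le100\delta$, which gives the second bound. The third follows because $\Pi_k1=1$ and $\mu(V\setminus\bigcup_iS_i)=\|1-\Pi_S1\|^2$.

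Finally, suppose that $\lambda_{k+1}^{3/2}\ge4C_0\lambda_k$, so that $\phi(S_i)\le\lambda_{k+1}/4$. Replace each $S_i$ by a tight subset of no larger conductance. If one of these were not a $(\lambda_{k+1}/8)$-expander, Lemma~\ref{lem:tight}(a) would give $k+1$ disjoint sets of conductance less than $\lambda_{k+1}/2$. This contradicts (\ref{eq:easy}). $\Box$

\section*{References}
\footnotesize
\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=2pt}
\item Bonami, A. (1970). \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. {\em Annales de l'Institut Fourier} 20(2), 335--402.
\item Coifman, R. and S. Lafon (2006). Diffusion maps. {\em Applied and Computational Harmonic Analysis} 21, 5--30.
\item Davies, E. B. (1982). Metastable states of symmetric Markov semigroups II. {\em Journal of the London Mathematical Society} 26, 541--556.
\item Kitaev, A. (2024). Almost-idempotent quantum channels and approximate $C^*$-algebras. arXiv:2405.02434.
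\item Kun, G. (2016). On sofic approximations of property (T) groups. arXiv:1606.04471.
\item Kwok, T. C., L. C. Lau, Y. T. Lee, S. Oveis Gharan, and L. Trevisan (2013). Improved Cheeger's inequality: analysis of spectral partitioning algorithms through higher order spectral gap. In {\em Proc. STOC}.
\item Lee, A. B. and L. Wasserman (2008). Spectral connectivity analysis. arXiv:0811.0121.
\item Lee, J. R., S. Oveis Gharan, and L. Trevisan (2014). Multiway spectral partitioning and higher-order Cheeger inequalities. {\em Journal of the ACM} 61(6). arXiv:1111.1055.
\item Li, Y. (2026). A sharp higher-order Cheeger inequality. arXiv:2609.35369.
\item Louis, A., P. Raghavendra, P. Tetali, and S. Vempala (2012). Many sparse cuts via higher eigenvalues. In {\em Proc. STOC}.
\item Macgregor, P. and H. Sun (2022). A tighter analysis of spectral clustering, and beyond. In {\em Proc. ICML}.
\item Miclo, L. (2008). On eigenfunctions of Markov processes on trees. {\em Probability Theory and Related Fields} 142, 561--594.
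\item Mueller, C. E. and F. B. Weissler (1982). Hypercontractivity for the heat semigroup for ultraspherical polynomials and on the $n$-sphere. {\em Journal of Functional Analysis} 48, 252--283.
\item Oveis Gharan, S. and L. Trevisan (2014). Partitioning into expanders. In {\em Proc. SODA}.
\item Peng, R., H. Sun, and L. Zanetti (2017). Partitioning well-clustered graphs: spectral clustering works! {\em SIAM Journal on Computing} 46(2), 710--743.
\item Sinclair, A. and M. Jerrum (1989). Approximate counting, uniform generation and rapidly mixing Markov chains. {\em Information and Computation} 82, 93--133.
\item Sinop, A. K. (2016). How to round subspaces: a new spectral clustering algorithm. In {\em Proc. SODA}.
\item Sun, H., Y. Zhang, and Y. Zhou (2026). Faster cluster decomposition with stronger bi-criteria guarantee. arXiv:2611.06008.
\item Tanaka, M. (2011). Multi-way expansion constants and partitions of a graph. arXiv:1112.3434.
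\item von Luxburg, U. (2007). A tutorial on spectral clustering. {\em Statistics and Computing} 17(4), 395--416.
\end{list}

\end{document}
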